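\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\del}{\partial}
\newcommand{\lag}{\mathsf{Lag}}

\title{Exact Lagrangian cobordisms need not be $h$-cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Quillen's plus construction can be carried out by an embedded Lagrangian cobordism. For a closed Lagrangian of dimension at least seven, any perfect normal subgroup of the fundamental group can be killed, provided it is finitely normally generated and dies in the ambient manifold. A variant gives, for each $n\geq 5$, an exact cobordism between closed $n$-dimensional Lagrangians in a Weinstein manifold which are not homotopy equivalent. This disproves the conjecture of Biran and Cornea that exact cobordisms are Hamiltonian suspensions. It also shows that the isomorphism class of a brane, in the Fukaya category or in the $\infty$-category of Lagrangian cobordisms, does not determine its fundamental group.
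\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a symplectic manifold of dimension $2n$. When $M$ is Liouville, Nadler and Tanaka~\cite{NT} assemble its branes and their cobordisms into a stable $\infty$-category $\lag_\Lambda(M)$, and Tanaka~\cite{Ta1,Ta2} constructs an exact functor $\Xi$ from $\lag_\Lambda(M)$ to modules over a Fukaya category. A cobordism which is compact away from its two ends is an invertible morphism, so $\Xi$ turns it into an isomorphism. The suspension of a Hamiltonian isotopy is a cobordism of this kind, and it has been expected that there are no others:

\begin{conj}[Biran--Cornea; see~\cite{Su}]\label{conj}
Every exact Lagrangian cobordism between two closed Lagrangians is Hamiltonian isotopic to the suspension of a Hamiltonian isotopy.
\end{conj}

We show that this is false, and that the two ends need not even be homotopy equivalent. The counterexamples come from a general existence theorem. In its statement, a \emph{plus cobordism} is the smooth cobordism that realizes the plus construction by $2$- and $3$-handles (Definition~\ref{defn.plus}).

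\begin{theorem}\label{theorem}
Let $L\subset M$ be a closed connected Lagrangian, and let $P$ be a normal subgroup of $\pi_1L$ with trivial image in $\pi_1M$. Assume one of the following.
\begin{enumerate}[(i)]
\item $n\geq 7$, and $P$ is perfect and is the normal closure of finitely many elements.
\item $n\geq 5$, and $P$ is the normal closure of the image of $\pi_1A$, where $A\subset L$ is a copy of the boundary of Mazur's contractible $4$-manifold with trivial normal bundle.
\end{enumerate}
Then there is an embedded Lagrangian cobordism $W\subset M\times T^*\RR$, from $L$ to a closed embedded Lagrangian $L^+$, which is a plus cobordism with kernel $P$. In particular, $H_*(W,L;\ZZ)=0$, the inclusion $L^+\to W$ is a simple homotopy equivalence, and
\[
\pi_1L^+\cong \pi_1L/P .
\]
The projection of $W$ to $T^*\RR$ can be taken arbitrarily close to the zero section. If $L$ is exact, so are $W$ and $L^+$.
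\end{theorem}

Let us review the evidence that supported Conjecture~\ref{conj}. Biran and Cornea~\cite{BC1} showed that an exact cobordism is a mod $2$ homology cobordism. Tanaka~\cite{Ta0} showed that it is an $h$-cobordism when $M$ is a simply connected cotangent bundle. Su\'arez~\cite{Su} showed that in high dimensions it is diffeomorphic to a cylinder, under topological hypotheses which include that both ends induce isomorphisms on $\pi_1$. Barraud and Su\'arez~\cite{BS} then proved that the ends always induce surjections on $\pi_1$, and that the cobordism is an $h$-cobordism when these surjections are injective. Theorem~\ref{theorem} says that injectivity can fail, and can do so with any perfect, finitely normally generated kernel.

\begin{remark}
The conditions on $P$ in (i) are natural ones. For any cobordism $W$ starting at $L$, the kernel of $\pi_1L\to\pi_1W$ dies in $\pi_1M$, because $L\to M$ factors through $W$. If $\pi_1L\to\pi_1W$ is onto, its kernel is finitely normally generated, since both groups are finitely presented. The kernel is perfect as soon as $H_*(W,L;\ZZ[\pi_1W])$ vanishes, and this is the group that Floer theory with local coefficients computes in~\cite{Su}.
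\end{remark}

\subsection{Applications}

We begin with the counterexample and end with the categorical consequences.

\begin{cor}\label{cor.counter}
For every $n\geq5$ there is a simply connected Weinstein manifold $M$ of dimension $2n$, with $c_1(M)=0$, which carries
\begin{enumerate}[(a)]
\item an exact cobordism from a closed Lagrangian that is not simply connected to one that is, and
\item an exact cobordism from a closed Lagrangian to itself that is not diffeomorphic to a cylinder.
\end{enumerate}
So Conjecture~\ref{conj} is false for all $n\geq5$, even for cobordisms with equal ends.
\end{cor}

\begin{proof}
Let $A$ be the boundary of Mazur's manifold and let $L=A\times S^{n-3}$. Attach Weinstein $2$-handles~\cite{We} to the disk cotangent bundle of $L$ along isotropic circles generating $\pi_1L$, and let $M$ be the completion. Since $L$ is stably parallelizable, $T^*L$ has $c_1=0$, and the handles can be framed so that $c_1(M)=0$. Now Theorem~\ref{theorem}(ii), with $P=\pi_1L$, gives (a).

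For (b), follow $W$ by its image under the rotation of $T^*\RR$ through the angle $\pi$. The result is a simply connected, hence exact, cobordism from $L$ to $L$.
\end{proof}

There is nothing special about this $L$. Attaching $2$-handles along normal generators of $P$ and applying Theorem~\ref{theorem}(i), we find:

\begin{cor}\label{cor.realize}
Let $L$ be any closed connected manifold of dimension at least $7$, and let $P\subset\pi_1L$ be any perfect, finitely normally generated normal subgroup. After attaching subcritical handles to $T^*L$, the zero section is exactly cobordant to an embedded Lagrangian with fundamental group $\pi_1L/P$.
\end{cor}

By theorems of Abouzaid and Kragh~\cite{Ab,Kr}, every closed exact Lagrangian in $T^*L$ itself is homotopy equivalent to $L$. The corollary shows that this conclusion does not survive subcritical surgery.\footnote{The recently announced counterexample to the nearby Lagrangian conjecture~\cite{OAI} is diffeomorphic to the zero section. We make no use of it.}

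The next statement involves no exactness, and applies to closed $M$ as well.

\begin{cor}
Let $M$ be simply connected and $n\geq7$. Every closed connected Lagrangian $L\subset M$ with $H_1(L;\ZZ)=0$ is Lagrangian cobordant to a simply connected Lagrangian with the same homology. In particular, if $M$ contains a Lagrangian integral homology sphere, it contains a Lagrangian homotopy sphere.
\end{cor}

\begin{proof}
Take $P=\pi_1L$.
\end{proof}

Finally, we return to $\lag_\Lambda(M)$.

\begin{cor}\label{cor.lag}
In Theorem~\ref{theorem}, suppose that $M$ is Liouville and that $L$ is a brane, that is, has a primitive, a grading and a relative Pin structure. Then $L^+$ has a brane structure for which $L\simeq L^+$ in $\lag_\Lambda(M)$ for every $\Lambda$, and hence in the Fukaya category. Thus equivalent closed branes can have different fundamental groups.
\end{cor}

\begin{proof}
The three decorations extend from $L$ to $W$, because $H^*(W,L)$ vanishes with coefficients in $\RR$, $\ZZ$ and $\ZZ/2$. The cobordism $W$ is bounded in the cotangent direction of $T^*\RR$, so it is an invertible morphism~\cite[Section~2.6]{Ta2}. Such a morphism induces an equivalence in the Fukaya category~\cite{Ta1}; see also~\cite{BC2}. For the last sentence, note that the Lagrangian $L$ in the proof of Corollary~\ref{cor.counter} is spin and has $H^1(L)=0$, so it is a brane.
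\end{proof}

One purpose of $\lag_\Lambda(M)$ is to lift the Fukaya category to spectra, and so to retain more of the topology of branes. Corollary~\ref{cor.lag} marks a limit to this: no functor out of $\lag_\Lambda(M)$ can tell $L$ from $L^+$.

\begin{remark}
Our method gives nothing when $n\leq4$, or when the kernel of $\pi_1L\to\pi_1M$ has no non-trivial perfect subgroup. In particular, we do not settle Conjecture~\ref{conj} for simply connected Lagrangians.
\end{remark}

\subsection{Outline of the proof}

We choose a submanifold $A\subset L$ which carries $P$, and a plus cobordism $N$ on $A$ of dimension $n-k$, with $k\geq1$. The $h$-principle places $N$ in $M$ as an isotropic submanifold that meets $L$ along $A$ (Lemma~\ref{lemma.chart}). Everything else happens in a small neighborhood of $N$.

The first step is a surgery along $N$,
\begin{equation}\label{step1}
L\ \rightsquigarrow\ L' .
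\end{equation}
The Lagrangian $L'$ has the topology we want, but it is only immersed. We arrange that its double points form one copy of $N$, so that they all have the same action. After a perturbation they become the critical points of
\[
\beta(x)+|y|^2,\qquad (x,y)\in N\times\RR^k,
\]
where $\beta$ is a Morse function on $N$. These critical points cancel in homology. They cannot be cancelled by changing the function, because $\pi_1A\to\pi_1N$ is not injective.

The main observation is that the sign of $|y|^2$ depends on a choice of polarization. A linear shear fixes one sheet of $L'$ and replaces the function by
\begin{equation}\label{flip}
\beta(x)-|y|^2 .
\end{equation}
For this function the $\pi_1$ obstruction is gone, and all critical points can be cancelled (Lemma~\ref{lemma.cancel}). Because the double points of $L'$ have equal action, the cancellation can be scaled down until it fits inside the sheared chart. This gives a regular homotopy
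\begin{equation}\label{step2}
L'\ \rightsquigarrow\ L^+
\end{equation}
ending at an embedded Lagrangian.

It remains to embed the trace of (\ref{step1}) and (\ref{step2}). A double point of a time slice is a double point of the trace only if its action is stationary in time. So we multiply all actions by a slowly growing factor.

\begin{remark}
Step (\ref{step1}) is a form of Legendrian ambient surgery~\cite{DR,BST}, or of Haug's antisurgery~\cite{Ha}. In symplectizations, where the ends are allowed to have Reeb chords, such surgeries are known to produce homology cobordisms that are not $h$-cobordisms; see~\cite{CDGG}. That an extra dimension can remove the critical points forced by a perfect fundamental group goes back to Mazur~\cite{Ma}, and is behind Damian's work on stable Morse numbers~\cite{Da}. Lazarev, Sylvan and Tanaka~\cite{LST} use stabilization in a related way to simplify Lagrangian disks. The final rescaling is a local version of the usual passage from a Legendrian isotopy to a Lagrangian concordance~\cite{Ch}. What is new here is the removal of all the double points created by the surgery.
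\end{remark}

\subsection{Some conventions}

All manifolds and maps are smooth, and Lagrangians are embedded unless we say otherwise. We write $(t,\tau)$ for the coordinates on $T^*\RR$. A \emph{Lagrangian cobordism} from $L$ to $L^+$ is a Lagrangian in $M\times T^*\RR$ which equals $L\times(-\infty,t_0]$ over $t\leq t_0$, equals $L^+\times[t_1,\infty)$ over $t\geq t_1$, and is compact in between. When $\omega=d\theta$, it is \emph{exact} if $\theta+\tau\,dt$ restricts to an exact form.

Points of a jet space $J^1Q=T^*Q\times\RR$ are written $(q,p,z)$, and the contact form is $dz-p\,dq$. Given an ordered pair of points, $\Delta z$ denotes the first $z$ coordinate minus the second, and similarly for $\Delta p$ and $\Delta\tau$.

\section{Recollections}

\subsection{Plus cobordisms}

\begin{defn}\label{defn.plus}
Let $A$ be a closed connected manifold. A \emph{plus cobordism} on $A$ is a cobordism $N$ from $A$ to a manifold $A^+$, obtained from $A\times[0,1]$ by attaching equally many $2$-handles and $3$-handles, whose incidence matrix over $\ZZ[\pi_1N]$ is the identity. Its \emph{kernel} is the kernel of the surjection $\pi_1A\to\pi_1N$.
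\end{defn}

For every local system $E$ on a plus cobordism we have
\begin{equation}\label{acyclic}
H_*(N,A;E)=0,\qquad H^*(N,A;E)=0 .
\end{equation}
Suppose that $\dim N\geq6$. Seen from $A^+$, the handles then have index at least $3$, and their incidence matrix is again the identity up to signs. So $A^+\to N$ is a simple homotopy equivalence.

\begin{lemma}[See~\cite{Ke2,GT}]\label{lemma.plus}
If $\dim A\geq5$, every perfect, finitely normally generated normal subgroup $P\subset\pi_1A$ is the kernel of a plus cobordism.
\end{lemma}

\begin{proof}
Attach $2$-handles along circles that normally generate $P$. This is possible because loops in a perfect subgroup preserve orientation. Call the result $N_1$, and put $\pi=\pi_1A/P$. The cover of $A$ with fundamental group $P$ has $H_1=0$, so $\pi_2N_1\to H_2(N_1,A;\ZZ[\pi])$ is onto. Lift the basis given by the handles to disjoint embedded $2$-spheres in the upper boundary. Changing the framing of the $i$th handle changes $w_2$ on the $i$th sphere and on no other. So we may assume that all the spheres have trivial normal bundle, and we attach $3$-handles along them.
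\end{proof}

\begin{example}\label{example.mazur}
Mazur's manifold~\cite{Ma} is a compact contractible $4$-manifold with one handle of each index $0,1,2$. Its boundary $A$ is a homology sphere with $\pi_1A\neq1$. Remove the $0$-handle and turn the rest upside down. One obtains a simply connected plus cobordism from $A$ to $S^3$, which we call the \emph{Mazur cobordism}.
\end{example}

\subsection{Cancelling critical points}\label{section.scob}

Let $X$ be a compact connected cobordism between manifolds with boundary. Let $\Theta$ be a Morse function on $X$ which is constant on the bottom and on the top, has no critical points on $\del X$, and has gradient tangent to the sides. In either of the following cases, $\Theta$ can be changed away from $\del X$ to a function without critical points.
\begin{enumerate}[(C1)]
\item $\dim X\geq6$, both ends induce isomorphisms on $\pi_1$, and the inclusion of the bottom is a simple homotopy equivalence. This is the $s$-cobordism theorem~\cite{Ke1}, in its relative form.
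\item $\Theta$ has exactly two critical points, of consecutive indices, and in an intermediate level set the attaching sphere is isotopic to one meeting the belt sphere transversely in one point~\cite[Lemma~4.7 and Theorem~5.4]{Mi}.
\end{enumerate}

\subsection{Isotropic submanifolds}

Let $Q$ be a compact manifold of dimension at most $n$, and let $A$ be a component of $\del Q$. We use two standard facts.
\begin{enumerate}
\item[(H)] (Gromov's $h$-principle~\cite{Gr}; see also~\cite[Chapter~14]{EM}.) Let $f:Q\to M$ be an isotropic immersion near $A$. Suppose that $df$ extends from a neighborhood of $A$ to a fiberwise injective bundle map $TQ\to f^*TM$ with isotropic image, and that $[f^*\omega]=0$ in $H^2(Q,A;\RR)$. Then $f$ is homotopic, relative to a neighborhood of $A$, to an isotropic immersion.
\item[(N)] (Weinstein's neighborhood theorem.) Let $Q$ be an isotropic submanifold of a symplectic manifold of dimension $2n$. An isotropic embedding $Q\to M$, together with an isomorphism of symplectic normal bundles, extends to a symplectic embedding of a neighborhood of $Q$. If the data come from a given symplectic embedding near $A$, the extension can be chosen to agree with it near $A$.
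\end{enumerate}

\subsection{Cusps}\label{section.cusps}

Let $w$ be a function on a manifold $Q$ with $0$ as a regular value. Set
\[
C(w)=\{(q,v)\in Q\times\RR : v^2=w(q)\},
\]
and map $C(w)$ to $J^1Q$ by
\begin{equation}\label{cusp}
(q,v)\mapsto \big(q,\ v\,dw_q,\ \tfrac23v^3\big).
\end{equation}
This map is Legendrian, since $d(\frac23v^3)=v\,d(v^2)=v\,dw$. Its projection to $T^*Q$ is a Lagrangian immersion. Indeed, over $\{w>0\}$ it consists of the graphs of $\pm d(\frac23w^{3/2})$, and along $v=0$ it sends $\del_v$ to the non-zero vertical vector $dw$. Two distinct points have the same image in $T^*Q$ precisely when they are $(q,\pm v)$ with $v>0$ and $dw_q=0$.

\section{$N$, topologically: The function (\ref{flip})}

In this section $N$ is a plus cobordism on $A$ which either has dimension at least $6$ or is the Mazur cobordism. We fix $k\geq1$.

Let $\beta:N\to[0,1]$ be a Morse function defining the handle decomposition, with $\beta^{-1}(0)=A$ and $\beta^{-1}(1)=A^+$. We write
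\[
\widehat N=\big(A\times(-\infty,0]\big)\cup N\cup\big(A^+\times[1,\infty)\big),
\]
and we extend $\beta$ to $\widehat N$ as the coordinate on the two collars.

\begin{lemma}\label{lemma.cancel}
For a suitable choice of $\beta$, there is a function $u$ with compact support in $\operatorname{int}N\times\RR^k$ such that
\[
\beta(x)-|y|^2+u(x,y)
\]
has no critical points.
\end{lemma}

\begin{proof}
Consider $\Theta=|y|^2-\beta$ on $\widehat N\times\RR^k$. We use its gradient for a product metric which is cylindrical on the collars. The critical points of $\Theta$ are those of $\beta$, placed at $y=0$, and their values lie in $(-1,0)$. Since the gradient flow expands $y$, their descending manifolds lie in $\{y=0\}$ and are the descending manifolds of $-\beta$.

The level set $\Theta^{-1}(-1)=\{\beta=1+|y|^2\}$ is a copy of $A^+\times\RR^k$. Every trajectory starting on it with $y\neq0$ reaches the level $0$. Let $X$ be what remains of $\Theta^{-1}[-1,0]$ after deleting the trajectories that start at $|y|>1$. Outside a compact set we have $|\nabla\Theta|\geq1$, so the part of any trajectory in $\Theta^{-1}[-1,0]$ outside that set has length at most $1$. Hence $X$ is compact. It is a cobordism as in Section~\ref{section.scob}, with bottom $A^+\times D^k$. Its handles are the handles of $N$, seen from $A^+$ and multiplied by $D^k$.

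Suppose that $m=\dim N\geq6$. The handles of $X$ have index $m-3$ or $m-2$, and coindex $k+3$ or $k+2$. All four numbers are at least $3$; this is where we use $k\geq1$. So both ends of $X$ induce isomorphisms on $\pi_1$. The inclusion of the bottom is a simple homotopy equivalence, because $A^+\to N$ is one. Thus (C1) applies.

Suppose instead that $N$ is the Mazur cobordism. Then $X$ is built on $S^3\times D^k$ from one $1$-handle and one $2$-handle. The level set between them has fundamental group $\ZZ$, and the attaching circle is a generator because $N$ is simply connected. This level set has dimension $k+3\geq4$, so homotopic embedded circles in it are isotopic. Thus (C2) applies.

In both cases we obtain a function $\Theta'$ without critical points which agrees with $\Theta$ outside a compact subset of $\operatorname{int}X$. Put $u=\Theta-\Theta'$. Its support lies over $\{0<\beta<R\}$ for some $R>1$. To finish, identify $N$ with $\{0\leq\beta\leq R\}$, divide $\beta$ and $u$ by $R$, and divide $y$ by $\sqrt R$.
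\end{proof}

\section{$N$, geometrically: The steps (\ref{step1}) and (\ref{step2})}

We keep $N$, $k$, $\beta$ and $u$ from Lemma~\ref{lemma.cancel}, and set
\[
B=\widehat N\times\RR^k,\qquad w_0(x,y)=-\beta(x)-|y|^2 .
\]
Let $L_0\subset T^*B$ be the image of $C(w_0)$. It is embedded, since $w_0$ has no critical points where it is non-negative. The coordinates $(v,y)$ identify it with $A\times\RR^{k+1}$. Let
\[
N_2=\{0\leq\beta\leq2,\ y=0\},
\]
regarded as a subset of the zero section of $T^*B$. This is an isotropic copy of $N$, and $N_2\cap L_0=A$.

This section is devoted to the following local form of Theorem~\ref{theorem}.

\begin{prop}\label{prop.model}
Let $U\subset T^*B$ be a neighborhood of $N_2$, and let $\eta>0$. There is a properly embedded Lagrangian $W_0\subset T^*B\times T^*\RR$ with the following properties.
\begin{enumerate}[(a)]
\item It equals $L_0\times(-\infty,-1]$ over $t\leq-1$, and $L_1\times[3,\infty)$ over $t\geq3$ for some embedded Lagrangian $L_1$.
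\item It agrees with $L_0\times\RR$ outside $K\times T^*\RR$ for some compact $K\subset U$, and $|\tau|<\eta$ on it.
\item As a smooth cobordism, it is obtained by attaching the handles of $N$, multiplied by $D^{k+1}$, along $A\times D^{k+1}\subset L_0$.
\end{enumerate}
\end{prop}

The construction has three small parameters. They are chosen in the order $\epsilon$, then $\kappa$, then $r$. Throughout, $\lambda:\RR\to[0,1]$ is a fixed function with $\lambda(t)=0$ for $t\leq0$, with $\lambda(t)=1$ for $t\geq1$, and with $\lambda'>0$ on $(0,1)$.

\subsection{Attaching the handles}

Given $0<\epsilon<1$, choose $\gamma:\RR\to\RR$ such that
\begin{itemize}
\item $\gamma(b)=-b$ for $b\leq-\epsilon$, and $\gamma(2)=0$;
\item $-1\leq\gamma'\leq0$, and $\gamma'$ vanishes exactly on $[0,1]$.
\end{itemize}
The value $c$ of $\gamma$ on $[0,1]$ lies in $(0,\epsilon)$. The function $\gamma(b)+b$ is non-negative, and is positive for $b\geq0$. Define
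\[
\gamma_t(b)=-b+\lambda(t)\big(\gamma(b)+b\big),\qquad
w(x,y,t)=\gamma_t(\beta(x))-|y|^2 .
\]
Then $\del_t\gamma_t\geq0$ and $-1\leq\gamma_t'\leq0$. Moreover, $\gamma_t'(b)$ vanishes only when $t\geq1$ and $b\in[0,1]$. So $\gamma_t$ has a unique zero. This zero is simple, and it increases from $0$ to $2$ as $t$ goes from $0$ to $1$.

\begin{lemma}\label{lemma.surgery}
The function $w$ on $B\times\RR$ has $0$ as a regular value, so (\ref{cusp}) defines a Legendrian map $C(w)\to J^1(B\times\RR)$. It has these properties.
\begin{enumerate}[(1)]
\item The function $t$ on $C(w)$ is Morse, and it gives the handle decomposition described in Proposition~\ref{prop.model}(c).
\item Suppose two distinct points of $C(w)$ have the same $t$ and the same image in $T^*B$. Then $t>0$, they lie over $N\times\{0\}$, and they can be ordered so that $\Delta z>0$ and $\Delta\tau\geq0$.
\item The part of $C(w)$ over $\beta\leq-\epsilon$ is independent of $t$. The part over $\beta\geq-2\epsilon$ projects into a compact set within distance $O(\sqrt\epsilon)$ of $N_2$, and on it $\tau=O(\sqrt\epsilon)$.
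\end{enumerate}
\end{lemma}

\begin{proof}
At a zero of $w$, the derivative of $w$ along $B$ vanishes only if $y=0$ and $x$ is a critical point of $\beta$. In that case the zero $\beta(x)$ of $\gamma_t$ lies in $(0,1)$. So $0<t<1$ and $\del_tw>0$. This proves that $0$ is a regular value.

(1) The critical points of $t$ on $C(w)$ are the points just described, with $v=0$. The group $O(k+1)$ acts on $C(w)=\{v^2+|y|^2=\gamma_t(\beta)\}$ through the coordinates $(v,y)$. Its fixed locus $\{\gamma_t(\beta)=0\}$ is a copy of $\widehat N$ with trivial normal bundle. Over $0<t<1$ this locus is cut out by
\[
\lambda(t)=\frac{\beta}{\beta+\gamma(\beta)},
\]
so there $t$ is a function of $\beta$ with positive derivative. At each critical point $\del_t\gamma_t>0$, so the Hessian of $t$ is positive definite in the directions $(v,y)$. Hence, for an invariant metric, all descending manifolds lie in the fixed locus and are those of $\beta$.

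(2) By Section~\ref{section.cusps}, the two points are $(x,y,t,\pm v)$ with $v>0$, $y=0$ and $\gamma_t'(\beta)\,d\beta=0$ at $x$. So $x\in N$. The equation $\gamma_t(\beta(x))=v^2>0$ then forces $t>0$. Finally, $\Delta z=\frac43v^3$ and $\Delta\tau=2v\,\del_t\gamma_t$.

(3) The first claim is clear. Over $\beta\geq-2\epsilon$ we have $\beta\leq2$ and $v^2+|y|^2\leq2\epsilon$. There $dw$ is bounded independently of $\epsilon$, and the cotangent coordinates are $v\,dw$.
\end{proof}

We now fix $\epsilon$ so small that the compact set in (3) lies in $U$, and that $|\tau|<\eta/2$ on $C(w)$.

\subsection{Removing the double points of the end}

For $t\geq1$ our Lagrangian is a product $L'\times[1,\infty)$, where $L'$ is the immersed Lagrangian defined by
\[
w_1=\gamma(\beta)-|y|^2 .
\]
Over $\{w_1>0\}$ it has two sheets $S_\pm$, the graphs of $\pm d(\frac23w_1^{3/2})$. These meet exactly along the subset $N\times\{0\}$ of the zero section, and $L'$ has no other double points. Put $\delta=\frac43\gamma^{3/2}$. This function is constant on $[0,1]$, and has negative derivative elsewhere in $(-\infty,2)$.

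\begin{lemma}\label{lemma.shear}
There are a neighborhood $V\subset U$ of $N\times\{0\}$, lying over $\{w_1>c/2,\ \beta>-\epsilon\}$, and an exact symplectic embedding $\varphi:V\to T^*B$ fixing $N\times\{0\}$, such that within $\varphi(V)$
\begin{itemize}
\item $\varphi(S_-)$ is the zero section, and
\item $\varphi(S_+)$ is the graph of $dh$, where $h(x,y)=\delta(\beta(x))+|y|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We compose three exact symplectic maps. The first is translation by $d(\frac23w_1^{3/2})$. It takes $S_-$ to the zero section, and $S_+$ to the graph of $d(\frac43w_1^{3/2})$.

Near $N\times\{0\}$ we can write
\[
\tfrac43w_1^{3/2}=\delta(\beta(x))-|y|^2\,e(x,|y|^2)
\]
with $e$ smooth and positive. The second map is the cotangent lift of the change of coordinates $(x,y)\mapsto(x,\sqrt e\,y)$. After it, $S_+$ is the graph of $d(\delta(\beta)-|y|^2)$.

Let $\zeta$ be the cotangent coordinate dual to $y$. The third map is the shear $(y,\zeta)\mapsto(y+\zeta,\zeta)$. It changes $\zeta\,dy$ by $d(\frac12|\zeta|^2)$, fixes $\{\zeta=0\}$, and takes $\{\zeta=-2y\}$ to $\{\zeta=2y\}$.
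\end{proof}

Choose $a>0$ so small that the graph of $dh$ over
\[
D=\{-a\leq\beta\leq1+a,\ |y|\leq a\}
\]
lies in $\varphi(V)$. Let $\chi_1(y)$ be a cutoff function supported in $\{|y|<a\}$ and equal to $1$ on $\{|y|\leq a/2\}$. Let $\chi_2$ be a cutoff function supported in $(-a,1+a)$ and equal to $1$ near $[0,1]$. For $r>0$ define
\[
\psi_r(x,y)=-r^2\Big(\chi_1(y)\,\chi_2(\beta(x))\,\beta(x)+u(x,y/r)\Big).
\]

\begin{lemma}\label{lemma.small}
For small $r$, the function $\psi_r$ is supported in the interior of $D$, it satisfies $\psi_r=O(r^2)$ and $d\psi_r=O(r)$, and $h+\psi_r$ has no critical points in $D$.
\end{lemma}

\begin{proof}
For small $r$, the term $u(x,y/r)$ is supported in $\operatorname{int}N\times\{|y|<a/2\}$. The claims about the support and the size of $\psi_r$ follow. We look for critical points in three regions.

Where $|y|\geq a/2$, the derivative of $h+\psi_r$ in $y$ is $2y+O(r^2)$, which is non-zero.

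Where $|y|\leq a/2$ and $x\in N$, we have
\[
h+\psi_r=\delta(0)-r^2\Big(\beta(x)-|y/r|^2+u(x,y/r)\Big).
\]
This has no critical points, by Lemma~\ref{lemma.cancel}.

Where $|y|\leq a/2$ and $x\notin N$, the function $\beta$ is a coordinate, and the derivative in that coordinate is $\delta'(\beta)-r^2(\chi_2(\beta)\beta)'$. Near $\beta\in[0,1]$ this is at most $-r^2$. Elsewhere in $D$ it is negative for small $r$, because $\delta'$ is negative and bounded away from zero there.
\end{proof}

We now alter $C(w)$ over $t\geq1$. In the chart $\varphi\times\mathrm{id}_{T^*\RR}$, we replace the sheet $S_+\times[1,\infty)$ by the graph of the differential of
\[
h(x,y)+\lambda(t-1)\,\psi_r(x,y).
\]
For small $r$ this graph stays inside the chart, since $d\psi_r=O(r)$. For $t\geq2$ the time slices no longer depend on $t$, and they are embedded by Lemma~\ref{lemma.small}.

The altered Lagrangian still has a Legendrian lift. Indeed, write $p\,dq=\varphi^*(p\,dq)+dG$ on $V$. Over $D$, the old coordinate $z$ on $S_+$ equals $h+G$ plus a constant. We define the new one to be $h+\lambda(t-1)\psi_r+G$ plus the same constant. It differs from the old one by $O(r)$, and agrees with it off the support of $\psi_r$. Call the resulting Legendrian map
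\[
j:C(w)\to J^1(B\times\RR).
\]

\begin{lemma}\label{lemma.pairs}
There is a constant $C$, independent of $r$, such that the following holds for small $r$. Suppose that two distinct points have the same $t$ and the same image in $T^*B$ under $j$. Then $0<t<2$, and the points can be ordered so that
\[
\Delta z>0\qquad\text{and}\qquad\Delta\tau\geq-Cr^2\,\Delta z .
\]
\end{lemma}

\begin{proof}
For $t\leq1$ this is Lemma~\ref{lemma.surgery}(2), and for $t\geq2$ there are no such pairs. For $1\leq t<2$ the common image lies in $V$, with one point on the altered upper sheet and the other on $S_-$. Put $c_0=\frac23(c/2)^{3/2}$. In $V$ we have $z\leq-c_0$ on $S_-$, and $z\geq c_0-O(r)$ on the upper sheet. So $\Delta z\geq c_0$ for small $r$. On the other hand, $\Delta\tau=\lambda'(t-1)\psi_r=O(r^2)$.
\end{proof}

\subsection{Removing the double points of the trace}

\begin{proof}[Proof of Proposition~\ref{prop.model}]
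Choose a function $\sigma(t)$ which vanishes for $t\leq-1$, has $\sigma'=1$ on $[0,2]$, and is constant for $t\geq3$. Choose a cutoff function $\chi_3$ which vanishes on $(-\infty,-2\epsilon]$ and equals $1$ on $[-\epsilon,\infty)$. For $\kappa>0$, set
\[
\rho(x,y,t)=\kappa\,\sigma(t)\,\chi_3(\beta(x)).
\]
Multiplication of functions by $e^\rho$ induces the contactomorphism
\[
(q,p,z)\mapsto\big(q,\ e^\rho(p+z\,d\rho),\ e^\rho z\big)
\]
of $J^1(B\times\RR)$. Compose $j$ with this map, and project to $T^*(B\times\RR)$. The result is a proper Lagrangian immersion, whose image we call $W_0$.

We claim that this immersion is injective. If two distinct points have the same image, then their images under $j$ lie over the same $q=(x,y,t)$ and satisfy
\begin{equation}\label{double}
\Delta p+\Delta z\,d\rho=0 .
\end{equation}

Suppose first that $\beta(x)<-\epsilon$. Here $j$ is the unaltered map defined by $w_0$, and the two points have coordinates $\pm v$ with $v>0$. The $d\beta$ component of (\ref{double}) reads
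\[
-2v+\tfrac43v^3\kappa\,\sigma\chi_3'=0 .
\]
On the support of $\chi_3'$ we have $v^2\leq2\epsilon$. So this equation has no solutions once $\kappa$ is small, and the required smallness does not depend on $r$.

Suppose next that $\beta(x)\geq-\epsilon$. Here $d\rho=\kappa\sigma'dt$, so (\ref{double}) says that the two points have the same image in $T^*B$ under $j$, and that $\Delta\tau+\kappa\sigma'\Delta z=0$. By Lemma~\ref{lemma.pairs} we have $\sigma'(t)=1$, and
\[
\Delta\tau+\kappa\,\Delta z\geq(\kappa-Cr^2)\,\Delta z .
\]
Having fixed $\kappa$, we take $r$ so small that $Cr^2<\kappa$. Then the right side is positive, a contradiction.

So $W_0$ is embedded. Over $t\leq-1$ and over $t\geq3$, both $j$ and $\rho$ are independent of $t$, and $\rho=0$ in the first region. This gives (a). Over $\beta\leq-2\epsilon$, the Lagrangian $W_0$ is $L_0\times\RR$. Over $\beta\geq-2\epsilon$, its points differ by $O(\kappa)+O(r)$ from those in Lemma~\ref{lemma.surgery}(3). This gives (b) for small $\kappa$ and $r$. Finally, we have changed neither the manifold $C(w)$ nor the function $t$ on it, so (c) is Lemma~\ref{lemma.surgery}(1).
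\end{proof}

\section{$N$, inside $M$}

We continue with the notation of the previous section. Now let $L\subset M$ be a closed Lagrangian of dimension $n=\dim N+k$, and suppose that $A$ is embedded in $L$ with trivial normal bundle.

\begin{lemma}\label{lemma.chart}
Assume that the kernel of $N$ has trivial image in $\pi_1M$. Then there are a neighborhood $U\subset T^*B$ of $N_2$ and a symplectic embedding $\Psi:U\to M$, restricting to the given embedding on $A$, such that $\Psi^{-1}(L)=L_0\cap U$.
\end{lemma}

\begin{proof}
A trivialization of the normal bundle identifies a neighborhood of $A$ in $L_0\cong A\times\RR^{k+1}$ with a neighborhood of $A$ in $L$. By the Lagrangian neighborhood theorem, this identification extends to a symplectic embedding $\Psi_0$ of a neighborhood of $A$ in $T^*B$, with $\Psi_0^{-1}(L)=L_0$ there. In particular, $\Psi_0$ embeds a collar of $A$ in $N_2$ isotropically, and the collar meets $L$ only along $A$. We extend this embedding over $N_2\cong N$ in four steps.

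First we extend it as a map $f:N_2\to M$. It extends over the $2$-handles by the hypothesis on the kernel. The obstruction to extending over the $3$-handles, after changing the map on the $2$-handles, lies in $H^3(N,A;\pi_2M)$. The coefficients form a local system on $N$, so this group vanishes by (\ref{acyclic}).

Next we make $f$ an isotropic immersion. The space of isotropic injections $T_xN_2\to T_{f(x)}M$ is homotopy equivalent to $U(n)/U(k)$, which is $2$-connected since $k\geq1$. As $N$ is built from $A$ by handles of index at most $3$, the bundle map required in (H) exists. The class $[f^*\omega]$ vanishes by (\ref{acyclic}). So (H) applies.

Third, each sheet of an isotropic immersion can be moved locally in any direction by a Hamiltonian isotopy, so the usual general position arguments are available. Since $2\dim N<2n$ and $\dim N+n<2n$, a perturbation fixed near $A$ makes $f$ an embedding with $f(N_2)\cap L=A$.

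Finally, the symplectic normal bundle of $N_2$ in $T^*B$ is trivial, so $\Psi_0$ trivializes the symplectic normal bundle of $f$ near $A$. The obstructions to extending this trivialization lie in the groups $H^{i+1}(N,A;\pi_iU(k))$, which vanish by (\ref{acyclic}). By (N), the embedding $f$ extends to a symplectic embedding $\Psi$ of a neighborhood $U$ of $N_2$, equal to $\Psi_0$ near $A$.

Away from $A$, the compact set $N_2$ misses $L_0$ and its image misses $L$. So $\Psi^{-1}(L)=L_0\cap U$ after shrinking $U$.
\end{proof}

\section{Proof of Theorem~\ref{theorem}}

In case (ii) the submanifold $A$ is given to us. In case (i) we must find it.

\begin{lemma}\label{lemma.A}
A closed connected manifold $L$ of dimension $n\geq7$ contains a closed connected submanifold $A$ of codimension $2$, with trivial normal bundle, such that $\pi_1A\to\pi_1L$ is an isomorphism.
\end{lemma}

\begin{proof}
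Choose a handle decomposition of $L$ with one $0$-handle, and let $H$ be the union of the handles of index at most $2$. We claim that $H\cong H'\times[-1,1]$ for some $(n-1)$-dimensional handlebody $H'$ with handles of index at most $2$.

Suppose this is known for the union $H_0\cong H_0'\times[-1,1]$ of the first few handles. The next attaching sphere has dimension at most $1$. By general position it can be moved off the spines of $H_0'\times\{\pm1\}$, and then into $\del H_0'\times\{0\}$. Its normal bundle in $\del H_0$ has rank at least $3$, so its framing can be deformed until the last vector points along $[-1,1]$. The new handle is then also a product with $[-1,1]$, which proves the claim.

Take $A=\del H'\times\{0\}$. Its normal bundle in $L$ is trivial. The manifold $H'$ is built from $A$ by handles of index at least $n-3\geq3$, so $A$ is connected and $\pi_1A\cong\pi_1H'\cong\pi_1L$.
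\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem}]
In case (i), take $A$ from Lemma~\ref{lemma.A} and put $k=1$. Since $\dim A=n-2\geq5$, Lemma~\ref{lemma.plus} provides a plus cobordism $N$ on $A$ whose kernel corresponds to $P$. It has dimension $n-1\geq6$. In case (ii), let $N$ be the Mazur cobordism and put $k=n-4\geq1$.

In both cases Lemma~\ref{lemma.cancel} applies, and the image of the kernel of $N$ normally generates $P$ in $\pi_1L$. Since $P$ dies in $\pi_1M$, Lemma~\ref{lemma.chart} gives a chart $\Psi:U\to M$. Let $W_0$ be the Lagrangian of Proposition~\ref{prop.model} for this $U$ and any $\eta>0$, and define
\[
W=\Big(\big(L\setminus\Psi(U)\big)\times\RR\Big)\ \cup\ (\Psi\times\mathrm{id})\Big(W_0\cap\big(U\times T^*\RR\big)\Big).
\]
By parts (a) and (b) of the proposition, $W$ is an embedded Lagrangian cobordism from $L$ to a closed embedded Lagrangian $L^+$, and $|\tau|<\eta$ on $W$.

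By part (c), $W$ is obtained from $L\times[0,1]$ by attaching the handles of $N$, multiplied by $D^{k+1}$. So $\pi_1W=\pi_1L/P$. The incidence matrix of $W$ is the image of that of $N$ under $\ZZ[\pi_1N]\to\ZZ[\pi_1W]$, and is therefore the identity. Thus $W$ is a plus cobordism on $L$ with kernel $P$. Since $\dim W\geq6$, the inclusion $L^+\to W$ is a simple homotopy equivalence.

Finally, suppose that $\omega=d\theta$ and that $L$ is exact. The form $\theta+\tau\,dt$ is closed on $W$ and exact on $L$. The restriction $H^1(W;\RR)\to H^1(L;\RR)$ is injective by (\ref{acyclic}). So the form is exact on $W$, and hence on $L^+$.
\end{proof}

\begin{thebibliography}{CDGG}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. 189 (2012).

\bibitem[BS]{BS} J.-F. Barraud and L. S. Su\'arez, \emph{The fundamental group of a rigid Lagrangian cobordism}, Ann. Math. Qu\'ebec 43 (2019).

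\bibitem[BC1]{BC1} P. Biran and O. Cornea, \emph{Lagrangian cobordism. I}, J. Amer. Math. Soc. 26 (2013).

\bibitem[BC2]{BC2} P. Biran and O. Cornea, \emph{Lagrangian cobordism and Fukaya categories}, Geom. Funct. Anal. 24 (2014).

\bibitem[BST]{BST} F. Bourgeois, J. Sabloff and L. Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. 15 (2015).

\bibitem[Ch]{Ch} B. Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. 10 (2010).

\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \emph{Floer theory for Lagrangian cobordisms}, J. Differential Geom. 114 (2020).

\bibitem[Da]{Da} M. Damian, \emph{On the stable Morse number of a closed manifold}, Bull. London Math. Soc. 34 (2002).

\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).

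\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[GT]{GT} C. Guilbault and F. Tinsley, \emph{Spherical alterations of handles: embedding the manifold plus construction}, Algebr. Geom. Topol. 13 (2013).

\bibitem[Ha]{Ha} L. Haug, \emph{Lagrangian antisurgery}, Math. Res. Lett. 27 (2020).

\bibitem[Ke1]{Ke1} M. Kervaire, \emph{Le th\'eor\`eme de Barden--Mazur--Stallings}, Comment. Math. Helv. 40 (1965).

\bibitem[Ke2]{Ke2} M. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969).

\bibitem[Kr]{Kr} T. Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, Geom. Topol. 17 (2013).

\bibitem[LST]{LST} O. Lazarev, Z. Sylvan and H. L. Tanaka, \emph{Localization and flexibilization in symplectic geometry}, preprint.

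\bibitem[Ma]{Ma} B. Mazur, \emph{A note on some contractible $4$-manifolds}, Ann. of Math. 73 (1961).

\bibitem[Mi]{Mi} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton Univ. Press, 1965.

\bibitem[NT]{NT} D. Nadler and H. L. Tanaka, \emph{A stable $\infty$-category of Lagrangian cobordisms}, Adv. Math. 366 (2020).

\bibitem[OAI]{OAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026.

\bibitem[Su]{Su} L. S. Su\'arez, \emph{Exact Lagrangian cobordism and pseudo-isotopy}, Internat. J. Math. 28 (2017).

\bibitem[Ta0]{Ta0} H. L. Tanaka, \emph{In simply connected cotangent bundles, exact Lagrangian cobordisms are $h$-cobordisms}, Adv. Geom. 21 (2021).

\bibitem[Ta1]{Ta1} H. L. Tanaka, \emph{The Fukaya category pairs with Lagrangian cobordisms}, arXiv:1607.04976.

\bibitem[Ta2]{Ta2} H. L. Tanaka, \emph{The Fukaya category pairs with Lagrangian cobordisms exactly}, arXiv:1609.08400.

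\bibitem[We]{We} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991).

\end{thebibliography}

\end{document}
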